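# Symmetry and uniqueness of ground state solutions for the Schrödinger–Poisson system with arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ground state solutions of the repulsive Schrödinger–Poisson system in $\mathbb R^3$ with nonlinearity $|u|^{p-1}u$. For $4\le p<5$, every frequency $\omega\ge0$ and every coupling constant, we prove that they are radially symmetric. We deduce that the ground state is nondegenerate and unique up to translation and phase. The case $\omega=0$ classifies the optimizers of the Coulomb–Sobolev inequality in $L^q$ for $5\le q<6$. The proof first produces an axis of symmetry by an equipartition argument, and then uses a quartic identity for the second variation. We give an application to radial doping profiles.

## 1. Introduction

We consider the Schrödinger–Poisson system

$$
\begin{cases}-\Delta u+\omega u+e\phi u=|u|^{p-1}u\\ -\Delta\phi=\frac e2\big(|u|^2-\rho(x)\big)\end{cases}\quad\text{in }\mathbb R^3, \tag{1.1}
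$$

where $\omega\ge0$, $e>0$ and $2<p<5$. It describes standing waves of charged particles with Coulomb repulsion and a local attraction. In semiconductor theory, $\rho$ is the doping profile. Our main concern is the case $\rho\equiv0$. Putting $\lambda=e^2/2$ and $Gf=\frac{\lambda}{4\pi|x|}*f$, we can then write (1.1) as

$$
-\Delta u+\omega u+G(|u|^2)u=|u|^{p-1}u\quad\text{in }\mathbb R^3. \tag{1.2}
$$

Ground state solutions of (1.2) were obtained by Azzollini and Pomponio [2] for $\omega>0$, and by Ianni and Ruiz [8] for $\omega=0$. Colin and Watanabe [4] obtained them for (1.1) with small $\rho$, using (1.2) as the problem at infinity.

Much less is known about their shape. Symmetrization lowers the kinetic energy but raises the Coulomb energy. The system is not cooperative, so moving planes do not apply, and the reflection method [11, 12, 13] needs the opposite sign of the nonlocal term. Whether a ground state is radial was left open in both [2] and [8]. Symmetry and uniqueness are also the first two open problems listed by Mercuri, Moroz and Van Schaftingen [14]. The results we know of, such as [5, 18], are perturbative: they treat regimes in which (1.2) is close to the nonlinear Schrödinger equation. For the liquid drop model, which has the same competition of forces, minimizers were recently shown to be balls by Chodosh and Gianocca [3], by a different method.

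To state our results, we put $q=p+1$ and

$$
A(u)=\|\nabla u\|_2^2,\quad B(u)=\|u\|_2^2,\quad C(u)=\|u\|_q^q,\quad D(f,g)=\int f\,Gg,\quad D(f)=D(f,\bar f).
$$

The action is

$$
I(u)=\frac12A(u)+\frac\omega2B(u)+\frac14D(|u|^2)-\frac1qC(u).
$$

It is defined on $H^1(\mathbb R^3,\mathbb C)$ if $\omega>0$, and on $\{u\in\dot H^1: D(|u|^2)<\infty\}$ if $\omega=0$. A *ground state solution* is a nontrivial solution of least action.

**Theorem 1.1.** *Suppose that $4\le p<5$, $\omega\ge0$ and $\lambda>0$. Then every ground state solution of (1.2) has the form $cU(|x-x_0|)$ with $|c|=1$, $x_0\in\mathbb R^3$ and $U>0$.*

Once symmetry is known, ODE methods complete the classification.

**Theorem 1.2.** *Under the same assumptions, $U$ is uniquely determined by $(p,\omega,\lambda)$. Moreover, let $W=\omega+G(U^2)$. In the space $\{f:\int|\nabla f|^2+Wf^2<\infty\}$, the kernel of*

$$
Lf=-\Delta f+Wf-pU^{p-1}f+2U\,G(Uf)
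$$

*is spanned by $\partial_1U,\partial_2U,\partial_3U$.*

When $\omega=0$, the constant $\lambda$ can be scaled out, so no small parameter is available. In this case we obtain the following.

**Corollary 1.3.** *Let $5\le q<6$. The optimizers of the Coulomb–Sobolev inequality*

$$
\|v\|_q^q\le S_q\,A(v)^{\frac{5q-12}6}D(|v|^2)^{\frac{6-q}6}
$$

*are exactly the functions $aU(b|x-x_0|)$ with $a\in\mathbb C\setminus\{0\}$, $b>0$ and $x_0\in\mathbb R^3$. Here $U$ is the ground state for $\omega=0$.*

Our last result identifies the ground states found in [4] when the doping profile is radial and small. The coupling constant is again arbitrary.

**Theorem 1.4.** *Suppose that $4\le p<5$, $\omega>0$ and $e>0$. Let $\rho_0\ge0$ be a nonzero radial Schwartz function. For all small $\varepsilon>0$, the system (1.1) with $\rho=\varepsilon\rho_0$ has exactly one ground state solution up to phase, and it is radial.*

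Let us explain the proof of Theorem 1.1. We first test the second variation with conformal vector fields, weighted so that the Coulomb energy is invariant. This bounds the scale-invariant quantity $\lambda\int|x|u^2$ by an absolute constant.

Next we cut $u$ along two orthogonal planes and spread each quadrant over the whole space. This saves three quarters of the angular kinetic energy, but costs Coulomb energy. A topological argument places the planes so that the constraint is preserved exactly and the largest Coulomb mode is cancelled. The saving then exceeds the cost, unless $u$ is axially symmetric.

Finally, a solution that is axially symmetric but not radial has additional zero modes. Their products and a quartic identity contradict the fact that a ground state has Morse index one.

The assumption $p\ge4$ enters through the size of explicit constants. We do not settle the range $2<p<4$, which includes the cubic case.

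This paper is organized as follows. Section 2 contains preliminaries and Section 3 the moment estimates. We prove axial symmetry in Section 4 and Theorem 1.1 in Section 5. Theorem 1.2 and Corollary 1.3 are proved in Section 6, and Theorem 1.4 in Section 7. From now on, $4\le p<5$.

## 2. Variational setting and preliminaries

### 2.1. Characterization of ground states

Put $v_t(x)=t^2v(tx)$, $J(v)=\frac d{dt}I(v_t)|_{t=1}$ and

$$
K(v)=I(v)-\frac13J(v)=\frac\omega3B(v)+\frac{2(p-2)}{3q}C(v).
$$

For $v\ne0$, the map $t\mapsto I(v_t)$ has a unique critical point, which is its maximum. We use the following facts from [2, Section 2.2] and [8, Sections 2–3]. They extend to complex functions because $I(|v|)\le I(v)$.

**Proposition 2.1.** *Ground state solutions exist, and their action is $\sigma=\inf_{v\ne0}\max_{t>0}I(v_t)$. By the Nehari and Pohozaev identities, every solution satisfies $J(u)=0$ and*

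$$
\omega B(u)+\frac34D(|u|^2)=\frac{6-q}{2q}C(u)\le\frac1{10}C(u). \tag{2.1}
$$

**Lemma 2.2.** *If $K(v)=\sigma$, then $I(v)\ge\sigma$. If in addition $I(v)=\sigma$ and $I'(v)v=0$, then $v$ is a ground state solution.*

*Proof.* If $J(v)<0$, then $J(v_t)=0$ for some $t<1$. This gives $\sigma\le I(v_t)=K(v_t)<\sigma$, which is absurd. Hence $I(v)=\sigma+J(v)/3\ge\sigma$. At a minimizer, $I'(v)$ is a multiple of $K'(v)$. Since $K'(v)v>0$, the multiplier vanishes when $I'(v)v=0$. ∎

**Lemma 2.3.** *Up to a constant phase, a ground state solution $u$ is smooth and positive. It satisfies $|\nabla^ju|\le C_ju$ for all $j$, and $u\le C\exp(-c\sqrt{|x|})$.*

*Proof.* By Lemma 2.2, $A(|u|)=A(u)$ and $|u|$ is a ground state solution. Elliptic regularity and the strong maximum principle show that $|u|$ is smooth, bounded and positive. Hence the phase is constant. The Harnack and Schauder estimates give $|\nabla^ju|\le C_ju$.

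For the decay, note that $-\Delta u\le u^{p-1}u$ and $u\in L^3\cap L^6$ (see [8]), so $u^{p-1}\in L^{3/2}$. For large $R=|x|$, the $L^{3/2}$-norm of $u^{p-1}$ on $B_{R/2}(x)$ is small. Finitely many Moser iterations on the rescaled ball give $\|u\|_{L^{24}(B_{R/4}(x))}\le CR^{-3/8}$. By the Harnack inequality, $u(x)\le CR^{-3/8}$. Thus $u^{p-1}=o(1/|x|)$, whereas $G(u^2)\ge c/|x|$ at infinity. We conclude by comparison with $\exp(-c\sqrt{|x|})$. ∎

### 2.2. The second variation

Until the end of Section 5, $u>0$ is a ground state solution. We write $\Phi=G(u^2)$, $W=\omega+\Phi$, $B=B(u)$ and $C=C(u)$, and define $L$ as in Theorem 1.2 with $u$ in place of $U$.

For smooth $f,g$ with polynomially bounded derivatives, set

$$
Q(f,g)=\int uf\,L(ug)=\int u^2\nabla f\cdot\nabla g+2D(u^2f,u^2g)-(p-1)\int u^qfg,
$$

and $Q(f)=Q(f,\bar f)$. Lemma 2.3 justifies all integrations by parts below.

**Lemma 2.4.** *Let $\mu=\omega u^2+(p-2)u^q$.*

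(i) *If $\int\mu f=0$, then $Q(f)\ge0$.*

(ii) *If $f,\zeta$ are real and $Q(\zeta)<0$, then $Q(f)\ge Q(f,\zeta)^2/Q(\zeta)$.*

(iii) *We have $Q(1)<0$. The function $\zeta_0=2+x\cdot\nabla u/u$ satisfies*

$$
Q(f,\zeta_0)=-2\int\mu f,\qquad Q(\zeta_0)=-\omega B-\frac{2(p-2)(2p-1)}qC .
$$

*Proof.* Part (i) is the second-order condition for the minimum in Lemma 2.2. It shows that $Q$ is not negative definite on any plane, which gives (ii). By (2.1), $Q(1)=2D(u^2)-(p-1)C<0$. Differentiating the equation satisfied by $u_t$ at $t=1$ gives $uL(u\zeta_0)=-2\mu$, and (iii) follows. ∎

We will also use the following consequence of the Cauchy–Schwarz inequality:

$$
D(uy)\le\int\Phi\,y^2 . \tag{2.2}
$$

## 3. Moment estimates

We choose the origin so that $\int x\,u^q=0$, and put

$$
Y=\int|x|^2\Phi u^2,\qquad\Omega=\omega\int|x|^2u^2,\qquad Z=\int|x|^2u^q .
$$

**Lemma 3.1.** *We have*

$$
\int x\,\big(\Phi+\tfrac43\omega\big)u^2=0, \tag{3.1}
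$$

$$
Y+\Omega+\tfrac58Z\le\tfrac98B, \tag{3.2}
$$

$$
\tfrac32Y+2\Omega-Z\le B. \tag{3.3}
$$

*Proof.* Multiplying (1.2) by $x_iu$ and by $|x|^2u$, we find

$$
\int x_i(|\nabla u|^2+Wu^2)=0,\qquad S:=\int|x|^2|\nabla u|^2=3B+Z-Y-\Omega. \tag{3.4}
$$

For a vector field $\xi$ and a real Schwartz function $w$, we also have

$$
-\int w^2\,\xi\cdot\nabla G(w^2)=\frac\lambda{8\pi}\iint\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^3}w^2(x)w^2(y). \tag{3.5}
$$

**Step 1** (Conformal fields). Let $\xi_i=2x_ix-|x|^2\nabla x_i$ and $T_iw=\xi_i\cdot\nabla w+\frac52x_iw$. The symmetric part of $\nabla\xi_i$ is $2x_i\,\mathrm{Id}$, and

$$
(\xi_i(x)-\xi_i(y))\cdot(x-y)=(x_i+y_i)|x-y|^2.
$$

By (3.5), $\int G(w^2)\,w\,T_iw=0$. Therefore

$$
R_i(w):=I'(w)T_iw=\int x_i\Big(\frac32|\nabla w|^2-\frac\omega2w^2-\Big(\frac52-\frac6q\Big)|w|^q\Big).
$$

The identity $R_i(u)=0$ and (3.4) give (3.1).

Since $I'(u)=0$, we have $R_i'(u)h=\int h\,L(T_iu)$. Moreover $R_i'(u)u$ is a linear combination of $R_i(u)$ and $\int x_iu^q$, so it vanishes. Lemma 2.4 (ii) with $\zeta=1$ gives $R_i'(u)T_iu\ge0$. We sum over $i$, using

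$$
\sum_ix_i\xi_i=|x|^2x,\qquad\nabla u\cdot\nabla T_iu=\tfrac92x_i|\nabla u|^2+\tfrac12\xi_i\cdot\nabla|\nabla u|^2+\tfrac52u\,\partial_iu .
$$

The term containing $\omega$ cancels. Since $q\ge5$, we obtain

$$
0\le6S-\frac{45}4B-\frac{5(5q-12)(q-2)}{4q}Z\le6S-\frac{45}4B-\frac{39}4Z .
$$

By (3.4), this is (3.2).

**Step 2** (A virial identity). For $\xi=|x|^2x$, one has

$$
(\xi(x)-\xi(y))\cdot(x-y)=\tfrac12(|x|^2+|y|^2)|x-y|^2+\tfrac12(|x|^2-|y|^2)^2\le\tfrac32(|x|^2+|y|^2)|x-y|^2.
$$

So (3.5) with $w=u$ is at most $\frac32Y$. Also

$$
\int\nabla u\cdot\nabla(\xi\cdot\nabla u)=2\int(x\cdot\nabla u)^2-\tfrac32S\le\tfrac12S.
$$

Multiplying (1.2) by $\xi\cdot\nabla u$, we get $0\le\frac12S-\frac52\Omega-\frac74Y+\frac5qZ$. Now (3.3) follows from (3.4) and $q\ge5$. ∎

For $d\in\mathbb R^3$, we define

$$
\Lambda(d)=\frac\lambda{4\pi}\int|x-d|\,u^2.
$$

The next inequality comes from the ionization problem for atoms; see Nam [15] and Hundertmark, Pattakos and Schulz [7]. We include the short proof.

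**Lemma 3.2.** *For every $d$, we have $B\,\Lambda(d)\le\frac{1+\sqrt2}2\int|x-d|^2\Phi u^2$.*

*Proof.* Take $d$ as the origin and write $u^2=f_0+f_1$, where $f_0$ is the spherical mean. The cross terms in $\int|x|^2u^2G(u^2)$ vanish. The function $\psi=Gf_1=O(|x|^{-2})$ has zero spherical means. The Hardy inequality in the radial variable and the Poincaré inequality on spheres give

$$
\lambda\int|x|^2f_1\psi=\int|x|^2|\nabla\psi|^2-3\int\psi^2\ge\big(\tfrac94+2-3\big)\int\psi^2\ge0 .
$$

For $f_0$, we use Newton's theorem and $\frac{r^2+r'^2}{2\max(r,r')}\ge(\sqrt2-1)(r+r')$. ∎

**Proposition 3.3.** (i) *We have $\Lambda(0)<1.1$.*

(ii) *Let $e_1,e_2$ be orthonormal. Suppose that each plane $\{x\cdot e_i=d_i\}$ bisects the density $\mu_K=\omega u^2+\frac{2(p-2)}qu^q$. Then $d=d_1e_1+d_2e_2$ satisfies $\frac2\pi\Lambda(d)<0.754$.*

*Proof.* The combination $16\times$(3.2)$+10\times$(3.3) gives $31Y\le28B$. Thus (i) follows from Lemma 3.2.

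For (ii), note that $\omega B\le\frac18\cdot\frac{2(p-2)}qC$ by (2.1). Hence each side of each plane carries at least $\frac7{16}$ of the probability density $u^q/C$, which has mean zero. By Cantelli's inequality, $d_i^2$ is at most $\frac97$ times the variance of $x\cdot e_i$. So $C|d|^2\le\frac97Z$.

Using (3.1), Young's inequality and (2.1), we get

$$
\begin{aligned}
\int|x-d|^2\Phi u^2&=Y+\tfrac83\omega\int(d\cdot x)u^2+D(u^2)|d|^2\\
&\le Y+1.11\,\Omega+1.61\big(\omega B+\tfrac34D(u^2)\big)|d|^2\\
&\le Y+1.11\,\Omega+0.21\,Z .
\end{aligned}
$$

The combination $0.68\times$(3.2)$+0.215\times$(3.3) bounds this by $0.98B$. Finally, $0.98(1+\sqrt2)/\pi<0.754$. ∎

## 4. Axial symmetry of ground state solutions

We denote the mean over $\varphi\in\mathbb R/2\pi\mathbb Z$ by $\langle\cdot\rangle$.

### 4.1. An inequality on the circle

For a smooth real function $v$ on the circle, write $v^2=\sum_{n\in\mathbb Z}f_ne^{in\varphi}$. Put

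$$
a_1=\langle v^2\operatorname{sgn}\cos\varphi\rangle,\qquad a_2=\langle v^2\operatorname{sgn}\sin\varphi\rangle,\qquad a_3=\langle v^2\operatorname{sgn}\sin2\varphi\rangle,
$$

$$
c_n=2|f_n|^2,\qquad h_n=\sum_{j=2}^n\frac1{2j-1},\qquad R=\sum_{n\ge2}h_nc_n,\qquad P=\langle v^2\rangle\langle v'^2\rangle .
$$

**Lemma 4.1.** *We have $a_1^2+a_2^2+a_3^2+R\le3.97\,P$ and $a_3^2+R\le1.985\,P$.*

*Proof.* **Step 1.** Let $w$ be the primitive of $v^2-f_0$ with mean zero. Since $\langle w'w^2\rangle=0$, we have $\langle v^2w^2\rangle=f_0\langle w^2\rangle$. Hence, with sums over $n\ge1$,

$$
\sum c_n=-2\langle vv'w\rangle\le2\Big(P\sum\frac{c_n}{n^2}\Big)^{1/2}.
$$

Next, the sum $\sum_{k\in\mathbb Z}(k^2+(n-k)^2)^{-1}$ equals $\frac\pi n\coth\frac{\pi n}2$ for even $n$ and $\frac\pi n\tanh\frac{\pi n}2$ for odd $n$. We apply the Cauchy–Schwarz inequality to $f_n=\sum_k\hat v_k\hat v_{n-k}$ with these weights, and find

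$$
\sum nc_n\le\pi\coth\pi\sum_{k,l}(k^2+l^2)|\hat v_k\hat v_l|^2\le6.31P.
$$

For $\alpha,\beta>0$, put $w_n=\alpha-\beta n^{-2}+\frac n{50}-h_n$. The two estimates give

$$
\sum w_nc_n+R\le\Big(\frac{\alpha^2}\beta+0.1262\Big)P. \tag{4.1}
$$

**Step 2.** The Fourier series of the sign functions give

$$
a_1^2+a_2^2\le\frac8{\pi^2}\Big(\sum_{n\text{ odd}}\frac{\sqrt{c_n}}n\Big)^2,\qquad a_3^2\le\frac8{\pi^2}\Big(\sum_{n\text{ odd}}\frac{\sqrt{c_{2n}}}n\Big)^2. \tag{4.2}
$$

Since $h_n\le\frac12\log n$, we have $\frac n{50}-h_n\ge\frac12-\log5>-1.1095$. Also $\sum_{n\ge5,\text{ odd}}n^{-2}<0.123$ and $\pi^2/8>1.233$.

Take $\alpha=2.2$ and $\beta=1.26$. Then $w_1=0.96$, $w_3>1.58$, and $w_n>1.04$ for all $n\ge2$. Thus

$$
\sum_{n\text{ odd}}\frac1{n^2w_n}<\frac1{0.96}+\frac1{9\cdot1.58}+\frac{0.123}{1.04}<\frac{\pi^2}8,\qquad\sum_{n\text{ odd}}\frac1{n^2w_{2n}}<\frac{\pi^2}8.
$$

By (4.2) and the Cauchy–Schwarz inequality, $a_1^2+a_2^2+a_3^2\le\sum w_nc_n$. The first claim follows from (4.1).

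Now take $\alpha=\beta=1.85$. Then all $w_n$ are positive, $w_2>1.09$, $w_6>1$, and $w_n>0.72$ for $n\ge10$. Hence $\sum_{n\text{ odd}}(n^2w_{2n})^{-1}<1.2$. So $a_3^2\le\sum w_nc_n$, and the second claim follows. ∎

### 4.2. The Coulomb energy in cylindrical coordinates

Let $(e_1,e_2)$ be an orthonormal pair. Since $\mu_K>0$, the bisecting planes in Proposition 3.3 are unique and depend continuously on the pair. We use cylindrical coordinates about their intersection:

$$
x=d+s\cos\varphi\,e_1+s\sin\varphi\,e_2+z\,e_1\times e_2.
$$

Applying the notation of Section 4.1 to $v=u(s,z,\cdot)$, we obtain functions $f_n,a_i,R,P$ of $(s,z)$. All integrals and norms below are over $\mathbb R^3$.

For $f=f(s,z)$, put $D_n(f)=D(fe^{in\varphi})$. Then

$$
D_n(f)=\lambda\sup_{\psi=\psi(s,z)}\int\Big(2\operatorname{Re}f\bar\psi-|\nabla\psi|^2-\frac{n^2}{s^2}|\psi|^2\Big),
$$

so $D_0\ge D_1\ge\cdots$. The kernel of $D_n$ is

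$$
G_n=\frac\lambda{4\pi}\Big\langle\frac{\cos n\varphi}{\sqrt{2ss'(\chi-\cos\varphi)}}\Big\rangle,\qquad\chi=1+\frac{(s-s')^2+(z-z')^2}{2ss'} .
$$

The kernel $G_0-G_1$ is continuous and strictly positive, with value $\lambda/(2\pi^2s)$ on the diagonal.

Put $m=s\sqrt{f_0}$. Let $\mathcal A$ be the operator with kernel $m(s,z)(G_0-G_1)m(s',z')$ on axially symmetric $L^2$ functions. It is nonnegative. By Mercer's theorem, its trace is $\frac\lambda{2\pi^2}\int su^2\le\frac2\pi\Lambda(d)$. So its two largest eigenvalues $\nu_1\ge\nu_2$ satisfy

$$
\nu_1+\nu_2<0.754 . \tag{4.3}
$$

By the Perron–Frobenius theorem, $\nu_1$ is simple and has a positive normalized eigenfunction $\psi_1$.

**Lemma 4.2.** *For $n\ge1$, we have $D_{n-1}(f)-D_n(f)\le\frac{\nu_1}{2n-1}\|f/m\|_2^2$.*

*Proof.* Expanding in powers of $\cos\varphi$ shows that $G_n\ge0$. Averaging the derivative of $\sin n\varphi\sqrt{\chi-\cos\varphi}$ gives

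$$
4n\chi G_n=(2n-1)G_{n-1}+(2n+1)G_{n+1}.
$$

Hence $k_n=(2n-1)(G_{n-1}-G_n)$ satisfies $k_n-k_{n+1}=4n(\chi-1)G_n\ge0$. Since $k_n\to0$ for $\chi>1$, we get $0\le k_n\le k_1$. Thus $(2n-1)(D_{n-1}-D_n)(f)\le(D_0-D_1)(|f|)$. ∎

### 4.3. Choice of the axis

**Lemma 4.3.** *There is a pair $(e_1,e_2)$ such that $a_1/m$ and $a_2/m$ are orthogonal to $\psi_1$, and the four quadrants carry equal $\mu_K$-mass.*

*Proof.* The two planes already bisect $\mu_K$. So we need a zero of

$$
F(e_1,e_2)=\Big(\int\frac{a_1\psi_1}m,\ \int\frac{a_2\psi_1}m,\ \int\mu_K\operatorname{sgn}\sin2\varphi\Big).
$$

By dominated convergence, $\mathcal A$ depends continuously on the pair in Hilbert–Schmidt norm. Hence $\psi_1$ is continuous in $L^2$. By Lemma 4.1, $|a_i/m|^2\le4\langle|\nabla u|^2\rangle$. Thus $F$ is continuous on the closed 3-manifold of orthonormal pairs.

The dihedral group of order 8 acts freely on this manifold, and

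$$
F(-e_1,e_2)=(-F_1,F_2,-F_3),\qquad F(e_2,e_1)=(F_2,F_1,F_3).
$$

So $F$ is a section of a rank 3 vector bundle over the quotient. For fixed orthonormal vectors $a,b$, another section is

$$
\big(e_1\cdot a,\ e_2\cdot a,\ (e_1\cdot b)(e_2\cdot b)\big).
$$

It has exactly eight zeros, which are nondegenerate and form one orbit. The mod 2 Euler number of the bundle is therefore 1, and every continuous section has a zero. ∎

**Proposition 4.4.** *For the axis given by Lemma 4.3, $u$ does not depend on $\varphi$.*

*Proof.* Let $A_\varphi=\int u_\varphi^2/s^2$. For $j=0,1,2,3$, define

$$
u_j(s,z,\varphi)=u\big(s,z,\tfrac{j\pi}2+\tfrac{|\varphi|}2\big),\qquad|\varphi|\le\pi .
$$

These functions belong to $H^1$. By Lemma 4.3, $K(u_j)=\sigma$, so $I(u_j)\ge I(u)$ by Lemma 2.2. On average over $j$, the terms $B$ and $C$ are unchanged, while $A$ decreases by $\frac34A_\varphi$. Therefore

$$
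\frac32A_\varphi\le\mathcal L:=\frac14\sum_jD(u_j^2)-D(u^2). \tag{4.4}
$$

Since $D_n\le D_1$ for $n\ge1$, we have

$$
D(u_j^2)\le(D_0-D_1)(\langle u_j^2\rangle)+\big\langle D_1(u_j^2(\cdot,\varphi))\big\rangle.
$$

The average of the last term over $j$ is $\sum_nD_1(f_n)$. Moreover, the four functions $\langle u_j^2\rangle$ are $f_0+\epsilon_1a_1+\epsilon_2a_2+\epsilon_1\epsilon_2a_3$ with $\epsilon_i=\pm1$. Subtracting $D(u^2)=\sum_nD_{|n|}(f_n)$, we obtain

$$
\mathcal L\le\sum_{i=1}^3(D_0-D_1)(a_i)+\sum_{|n|\ge2}(D_1-D_{|n|})(f_n).
$$

We now apply Lemmas 4.2, 4.3 and 4.1:

$$
\mathcal L\le\int\frac{\nu_2(a_1^2+a_2^2+a_3^2+R)+(\nu_1-\nu_2)(a_3^2+R)}{m^2}\le1.985\,(\nu_1+\nu_2)\int\frac P{m^2}.
$$

Here $\int P/m^2=A_\varphi$, and $1.985\cdot0.754<\frac32$. By (4.3) and (4.4), $A_\varphi=0$. ∎

## 5. Radial symmetry of ground state solutions

### 5.1. A quartic identity

By a Killing field we mean a complex linear combination of infinitesimal translations and rotations. For Killing fields $X,X'$, put

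$$
g_X=\frac{Xu}u,\qquad F_{XX'}=\frac{(XX'+X'X)u}{2u}.
$$

**Lemma 5.1.** *We have $L(ug_X)=0$ and*

$$
uL(uF_{XX'})=p(p-1)u^qg_Xg_{X'}-2u^2\big[G(u^2g_Xg_{X'})+g_XG(u^2g_{X'})+g_{X'}G(u^2g_X)\big]. \tag{5.1}
$$

*Moreover, for four Killing fields $X_1,\dots,X_4$,*

$$
\sum\Big[Q(F_{X_iX_j},F_{X_kX_l})-2D(u^2g_{X_i}g_{X_j},u^2g_{X_k}g_{X_l})\Big]=-p(p-1)(p-2)\int u^q\prod_{i=1}^4g_{X_i}, \tag{5.2}
$$

*where the sum runs over the three splittings of $\{1,2,3,4\}$ into two pairs.*

*Proof.* By polarization, it suffices to treat a single real field $X$. It is skew-adjoint and commutes with $\Delta$ and $G$. Put $w=Xu$. Applying $X$ once and twice to (1.2) gives $Lw=0$ and

$$
L(Xw)=p(p-1)u^{p-2}w^2-2uG(w^2)-4wG(uw),
$$

which is (5.1). We multiply this by $Xw$ and integrate. The first term gives $-\frac13p(p-1)(p-2)\int u^{p-3}w^4$. The other two give

$$
-2D(uXw,w^2)-2D(X(w^2),uw)=-2D(uXw,w^2)+2D(w^2,X(uw))=2D(w^2).
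$$

This proves (5.2). ∎

### 5.2. Proof of Theorem 1.1

By Proposition 4.4, $u=u(s,z)$. The barycenter of $u^q$ lies on the axis, and we take it as the origin. Suppose by contradiction that $u$ is not radial about any point. Then $u_s$ and $zu_s-su_z$ are linearly independent.

**Step 1** (Choice of the fields). For $(\alpha,\beta)\in\mathbb C^2\setminus\{0\}$, let

$$
X=(\alpha+\beta z)(\partial_1+i\partial_2)-\beta(x_1+ix_2)\partial_z.
$$

Let $X'$ be its image under the reflection $x_2\mapsto-x_2$. Then

$$
g_X=ge^{i\varphi},\qquad g_{X'}=ge^{-i\varphi},\qquad g=\frac{\alpha u_s+\beta(zu_s-su_z)}u\not\equiv0 .
$$

A quadratic form on $\mathbb C^2$ has a nontrivial zero. So we can choose $(\alpha,\beta)$ such that

$$
\int\big(2\omega u^2+(p-2)q\,u^q\big)g^2=0. \tag{5.3}
$$

Put $k=|g|^2$ and

$$
(F_0,f_0)=(F_{X\bar X},\,k),\qquad(F_1,f_1)=(F_{XX'},\,g^2),\qquad(F_2,f_2)=(F_{X\bar X'},\,ke^{2i\varphi}).
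$$

A rotation about the axis multiplies $X$ by a unimodular constant. Thus the real function $F_0$ is axially symmetric, and it equals its mirror image $F_{X'\bar X'}$.

Integration by parts gives

$$
\int u^2F_j=-\int u^2f_j,\qquad\int u^qF_j=-p\int u^qf_j. \tag{5.4}
$$

Hence $\int\mu(F_j-f_j)=0$ for $j=1$ by (5.3), and for $j=2$ by symmetry. By Lemma 2.4 (i),

$$
Q(F_j-f_j)\ge0,\qquad j=1,2. \tag{5.5}
$$

**Step 2** (Upper bound for $Q(F_0)$). Put $y=uk$ and

$$
M=\int u^qk^2,\quad N=\int|\nabla y|^2,\quad H=\int\frac{y^2}{s^2},\quad\Gamma_j=\int u^2|\nabla f_j|^2,\quad E_j=D(u^2f_j).
$$

The identity (5.2) for $X,\bar X,X',\bar X'$ reads

$$
\sum_{j=0}^2Q(F_j)=-p(p-1)(p-2)M+2\sum_{j=0}^2E_j .
$$

The number $b=\operatorname{Re}D(u^2k\bar g_X,u^2g_X)$ is the same for all four fields, by conjugation and reflection. For $j=1,2$, (5.1) and the definition of $Q$ give

$$
\operatorname{Re}Q(F_j,\bar f_j)=p(p-1)M-2E_j-4b,\qquad Q(f_j)=\Gamma_j+2E_j-(p-1)M .
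$$

We have $\Gamma_1=4\int u^2k|\nabla g|^2$ and $\Gamma_2=\Gamma_0+4H$. So the identity $\operatorname{Re}Q(g_X,k\bar g_X)=0$ becomes

$$
8b=4(p-1)M-\Gamma_0-\Gamma_1-\Gamma_2 .
$$

Adding the two inequalities (5.5) and inserting these identities, we obtain

$$
Q(F_0)\le-(p-1)(p^2+2p-6)M-2\Gamma_0-\Gamma_1-\Gamma_2+2E_0+8E_1+8E_2 .
$$

Since $|f_1|=k$, we have $\Gamma_1\ge\Gamma_0$ and $E_1\le E_0$. Multiplying (1.2) by $uk^2$ and using (2.2), we also find

$$
\Gamma_0=N+\int Wy^2-M\ge N+\omega\int y^2+E_0-M.
$$

Therefore

$$
Q(F_0)\le-\big[(p-1)(p^2+2p-6)-4\big]M-4\omega\int y^2-4(N+H)+6E_0+8E_2. \tag{5.6}
$$

**Step 3** (Lower bound for $Q(F_0)$). By (5.4), $Q(F_0,\zeta_0)=2\int(\omega u^2+p(p-2)u^q)k$. Lemma 2.4 and the Cauchy–Schwarz inequality give

$$
Q(F_0)\ge-4\omega\int y^2-\frac{2p^2(p-2)(p+1)}{2p-1}M\ge-4\omega\int y^2-p^2(p-1)M,
$$

where we used $p<5$. We compare this with (5.6). Since $2(p-1)(p-3)\ge4$, it follows that

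$$
4(N+H)\le6E_0+8E_2. \tag{5.7}
$$

**Step 4** (Conclusion). We use two weighted Sobolev inequalities. The first is the sharp Hardy–Sobolev inequality of [6]:

$$
\int\frac{|\psi|^4}{|x|}\le\frac3{8\pi}\|\nabla\psi\|_2^4\qquad\text{for }\psi\in\dot H^1(\mathbb R^3). \tag{5.8}
$$

The second holds for $\psi=\psi(s,z)$ vanishing on the axis:

$$
\int\frac{|\psi|^4}s\le\frac1{2\pi^2}\int|\nabla\psi|^2\int\frac{|\psi|^2}{s^2}. \tag{5.9}
$$

To prove (5.9), apply the planar inequality $4\pi\|f\|_2^2\le\|\nabla f\|_1^2$ to $f=|\psi|^2$ in the $(s,z)$ half-plane, and then use the Cauchy–Schwarz inequality.

By Hölder's inequality, $s\le|x|$ and (5.9) applied to $y$,

$$
\lambda\Big(\int uy|\psi|\Big)^2\le4\pi\Lambda(0)\Big(\frac{NH}{2\pi^2}\Big)^{1/2}\Big(\int\frac{|\psi|^4}{|x|}\Big)^{1/2}.
$$

Recall that $D(f)=\lambda\sup_\psi|\int f\bar\psi|^2/\|\nabla\psi\|_2^2$. For $E_0$ we use (5.8). For $E_2$, the supremum may be restricted to functions $\psi(s,z)e^{2i\varphi}$. Their Dirichlet energy is at least $4\|\nabla\psi\|_2\|\psi/s\|_2$, and we use (5.9). This gives

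$$
E_0\le\sqrt{3/\pi}\,\Lambda(0)\sqrt{NH},\qquad E_2\le\frac{\Lambda(0)}{2\pi}\sqrt{NH}.
$$

Since $\Lambda(0)<1.1$, we get $6E_0+8E_2\le7.86\sqrt{NH}<4(N+H)$. This contradicts (5.7) and completes the proof. ∎

## 6. Uniqueness and nondegeneracy

Let $U$ be a positive radial ground state solution and $W=\omega+G(U^2)$. We first show that $U$ minimizes a local problem in which $W$ is held fixed. The ODE argument follows [9, 10, 17].

**Lemma 6.1.** *Every real radial function $v$ satisfies*

$$
\int|\nabla v|^2+Wv^2\ge C(U)^{1-2/q}\|v\|_q^2. \tag{6.1}
$$

*Proof.* Since $W\ge c/(1+r)$, a bound on the left side gives $|v|\le Cr^{-3/4}$ for $r\ge1$. The embedding of radial functions into $L^q$ is thus compact. So the quotient of the two sides has a positive radial minimizer $V$, which we normalize to solve $-\Delta V+WV=V^p$. It decays as in Lemma 2.3. It suffices to prove $V=U$.

Let $\alpha=\frac4{p+3}$, $\beta=(p-1)\alpha\in[\frac{12}7,2)$ and $\mathcal G=r^\beta W+\alpha(1-\alpha)r^{\beta-2}$. For $v\in\{U,V\}$ and $y=r^\alpha v$, define

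$$
P_v=\tfrac12r^\beta y'^2-\tfrac12\mathcal Gy^2+\tfrac1qy^q.
$$

Then $P_v'=-\frac12\mathcal G'y^2$, and $P_v$ vanishes at $0$ and at $\infty$.

**Step 1.** We claim that $P_v>0$. We have $\mathcal G'=r^{\beta-3}(\Theta-c_p)$, where

$$
\Theta=r^2(\beta W+rW'),\qquad0<c_p=(2-\beta)\alpha(1-\alpha)\le\tfrac1{14}.
$$

By Newton's theorem, $0\le-rW'\le W$. Thus $\Theta\ge\frac57r^2W\to\infty$, while $\Theta(0)=0$. A direct computation gives

$$
\Theta'\ge\lambda r\Big(2\beta\int_r^\infty U^2t\,dt-r^2U(r)^2\Big).
$$

Suppose that $\Theta(r)\le c_p$. Then $r^2W(r)\le\frac1{10}$, and $(tU)''\le W(r)\,tU$ for $t\ge r$. The maximum principle gives $tU(t)\ge e^{-1/3}rU(r)$ on $[r,2r]$. Hence

$$
\int_r^\infty U^2t\,dt\ge e^{-2/3}(\log2)\,r^2U(r)^2>\tfrac13r^2U(r)^2,
$$

and so $\Theta'(r)>0$. It follows that $\mathcal G'$ changes sign exactly once, from negative to positive. This proves the claim.

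**Step 2.** Suppose that $V\ne U$. The rest of the argument is symmetric in $U$ and $V$, so we may assume that $\eta=V/U$ satisfies $\eta(0)>1$. With $\mathcal X=\eta^2P_U-P_V$, we have

$$
(r^2U^2\eta')'=r^2U^q\eta(1-\eta^{p-1}),\qquad\mathcal X'=2\eta\eta'P_U,\qquad\mathcal X(0)=0 .
$$

So $\eta'<0$ near $0$. At a first zero of $\eta'$, we would have $\eta<1$ and $\mathcal X=(\eta^2-\eta^q)(r^\alpha U)^q/q>0$, although $\mathcal X$ has decreased from $0$. Hence $\eta'<0$ everywhere. Then $\eta$ is bounded, so $\mathcal X(\infty)=0$. This contradicts $\mathcal X'<0$. ∎

*Proof of Theorem 1.2.* **Uniqueness.** Let $U_1,U_2$ be positive radial ground state solutions with $t=C(U_2)/C(U_1)\ge1$. Put

$$
\theta=1-\tfrac2q\ge\tfrac12,\qquad\delta_{ij}=\frac{D(U_i^2,U_j^2)}{C(U_1)},\qquad\tau=t^\theta-1.
$$

Solutions satisfy $I=\frac\theta2C-\frac14D$. Hence

$$
\delta_{22}=\delta_{11}+2\theta(t-1)\le\delta_{11}+t^{2\theta}-1=\delta_{11}+2\tau+\tau^2 .
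$$

Applying (6.1) for $U_2$ to $v=U_1$ gives $\tau+\delta_{11}\le\delta_{12}\le\sqrt{\delta_{11}\delta_{22}}$. Squaring, we find $\tau^2\le\delta_{11}\tau^2$. Since $\delta_{11}<1$ by (2.1), we have $\tau=0$. Thus $\delta_{11}=\delta_{12}=\delta_{22}$. So $D(U_1^2-U_2^2)=0$ and $U_1=U_2$.

**Nondegeneracy.** The second-order condition in (6.1) states that, for radial $\xi$,

$$
\int|\nabla\xi|^2+(W-pU^{p-1})\xi^2\ge-\frac{p-1}{C(U)}\Big(\int U^p\xi\Big)^2. \tag{6.2}
$$

Let $L_\ell[\xi]$ be the quadratic form of $L$ at $\xi(r)Y_\ell$, where $Y_\ell$ is a spherical harmonic of degree $\ell$ with mean square 1. It equals the left side of (6.2) plus $\ell(\ell+1)\int\xi^2/r^2+2D(U\xi Y_\ell)$.

For $\ell=0$, testing $L\xi=0$ with $U$ gives $(p-1)\int U^p\xi=2D(U^2,U\xi)$. By (6.2) and the Cauchy–Schwarz inequality,

$$
0=L_0[\xi]\ge\Big(2-\frac{4D(U^2)}{(p-1)C(U)}\Big)D(U\xi).
$$

So $\xi=0$ by (2.1).

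For $\ell=1$, (6.2) shows that $L_1$ is positive definite on $\{\int U^p\xi=0\}$. Its kernel is therefore spanned by $U'$.

For $\ell\ge2$, we note that $L_1\ge0$ by Lemma 2.4 (i). The multipole expansion gives

$$
D(U\xi Y_1)\le\frac\lambda{12\pi}\Big(\int\frac{U|\xi|}{\sqrt r}\Big)^2\le\frac{\Lambda(0)}3\int\frac{\xi^2}{r^2}.
$$

Hence $L_\ell[\xi]\ge(4-\frac23\Lambda(0))\int\xi^2/r^2>0$ for $\xi\ne0$. ∎

*Proof of Corollary 1.3.* Let $\omega=0$ and $v\ne0$. After a dilation and multiplication by a constant, we may assume that $A(v)=A(U)$ and $D(|v|^2)=D(U^2)$. If $C(v)>C(U)$, then $\max_tI(v_t)<\sigma$, which is impossible. Thus $U$ is an optimizer. If $C(v)=C(U)$, then $v$ is a ground state solution by Lemma 2.2, and Theorems 1.1 and 1.2 apply. ∎

## 7. The case of a radial doping profile

*Proof of Theorem 1.4.* Put $V=G\rho_0$. Up to a constant, the action of (1.1) is $I_\varepsilon(v)=I(v)-\frac\varepsilon2\int V|v|^2$. By [4, Theorem 1.1, Lemma 3.9 and Remark 3.10], ground state solutions $u_\varepsilon$ exist for small $\varepsilon$. They are nonnegative up to phase, and

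$$
I_\varepsilon(u_\varepsilon)=\max_tI_\varepsilon((u_\varepsilon)_t)=\inf_{v\ne0}\max_tI_\varepsilon(v_t).
$$

The function $h(a)=\int V(x+a)U(x)^2dx$ equals $G(\rho_0*U^2)(a)$. It is radial and strictly decreasing, and $\nabla^2h(0)$ is negative definite.

**Step 1.** We show that $u_\varepsilon\to U$ in $H^1$. By the Nehari identity, $\|u_\varepsilon\|_{H^1}$ is bounded above and away from zero. Also $J(u_\varepsilon)=O(\varepsilon)$. So there are $t_\varepsilon\to1$ such that $v_\varepsilon=(u_\varepsilon)_{t_\varepsilon}$ satisfies $J(v_\varepsilon)=0$. Then $I(v_\varepsilon)\ge\sigma$ and

$$
I(v_\varepsilon)-\frac\varepsilon2\int Vv_\varepsilon^2\le\max_tI_\varepsilon(U_t)=\sigma-\frac\varepsilon2h(0)+o(\varepsilon). \tag{7.1}
$$

Minimizing sequences for $I$ on $\{J=0\}$ are relatively compact in $H^1$ up to translations [2, proof of Theorem 1.1]. By Theorems 1.1 and 1.2, $v_\varepsilon(\cdot+a_\varepsilon)\to U$ for some $a_\varepsilon$. Now (7.1) gives $h(a_\varepsilon)\ge h(0)+o(1)$, so $a_\varepsilon\to0$.

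**Step 2.** Suppose that along a sequence $\varepsilon\to0$, we have $Xu_\varepsilon\ne0$ for some infinitesimal rotation $X$ about the origin. Let $L_\varepsilon$ be the linearized operator at $u_\varepsilon$. Then $w_\varepsilon=Xu_\varepsilon/\|Xu_\varepsilon\|_{H^1}$ solves $L_\varepsilon w_\varepsilon=0$. Testing with $w_\varepsilon$ shows that $\int u_\varepsilon^{p-1}w_\varepsilon^2\ge c>0$. By Theorem 1.2, a subsequence converges weakly to $a\cdot\nabla U$ with $a\ne0$.

On the other hand, $L_\varepsilon\partial_iu_\varepsilon=\varepsilon u_\varepsilon\partial_iV$, so $\int u_\varepsilon w_\varepsilon\nabla V=0$. In the limit, this gives $\nabla^2h(0)a=0$, a contradiction.

Hence $u_\varepsilon$ is radial for small $\varepsilon$. By Theorem 1.2, $L$ is invertible on radial functions, and uniqueness follows from the implicit function theorem. ∎

**Remark 7.1.** Sections 3 and 5 use minimality only through the positivity of $u$ and the second-order condition of Lemma 2.4. For local equations, symmetry has been derived from Morse index bounds in [1, 16], by arguments that rely on the maximum principle. Here the identity (5.2) takes its place.
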